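\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\id}{{\rm id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\da}{{\bf d}_1}
\newcommand{\di}{{\bf d}_\infty}
\newcommand{\sa}{\mathsf a}
\newcommand{\bU}{\overline U}
\newcommand{\tU}{\widetilde U}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Differentiable solutions of the master equation]{Differentiable solutions of the master equation for Mean Field Games with no idiosyncratic noise}
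\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a common noise which is nondegenerate in space prevents shocks in the master equation of monotone Mean Field Games without idiosyncratic noise. The noise can be arbitrarily small and smooth, and the data need not be convex in space. In every dimension $d\geq 2$, the equation has a unique solution which, at measures with bounded density, is continuously differentiable in both variables and satisfies the equation pointwise. If the spectrum of the noise decays polynomially, the derivatives are H\"older continuous, and the solution is $C^{2,\gamma}$ in space at every smooth positive density.
\end{abstract}

\maketitle

\section*{Introduction}

We show that common noise alone can remove the shocks from the master equation of Mean Field Games (MFG for short). We consider games on the torus $\T$ which are monotone in the sense of Lasry and Lions, and in which every player follows the dynamics
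$$
dX_t=a_t\,dt+\sum_{k\geq 1}\sigma_k(X_t)\,dW^k_t .
$$
Here $a$ is the control, the $\sigma_k$ are smooth vector fields, and the independent Brownian motions $W^k$ are the same for all players. The time-independent master equation is
\begin{equation}\label{ME}
\begin{split}
&U(x,m)-\cL U(x,m)+H(D_xU(x,m),x)\\
&\qquad+\int_{\T}D_mU(x,m,y)\cdot D_pH(D_xU(y,m),y)\,m(dy)=F(x,m),
\end{split}
\end{equation}
where $x\in\T$, $m$ is a probability measure on $\T$, $H$ is the Hamiltonian and $F$ is the coupling. The operator $\cL$ generates the motion of $(x,m)$ under the noise. With $Q(x,y)=\sum_k\sigma_k(x)\otimes\sigma_k(y)$, it acts on smooth functions by
\begin{align*}
\cL U={}&\frac12Q(x,x):D^2_{xx}U+\int Q(x,y):D^2_{xm}U\,m(dy)+\frac12\int Q(y,y):D^2_{ym}U\,m(dy)\\
&+\frac12\iint Q(y,y'):D^2_{mm}U\,m(dy)m(dy').
\end{align*}
See \cite{CDLL,CaDe} for the derivatives with respect to $m$.

Cardaliaguet and Souganidis \cite{CS} studied \eqref{ME} in $\R^d$ when the $\sigma_k$ are the $d$ constant fields $\sqrt{2\beta}e_k$. They point out that such a noise does not prevent shocks, and that one should expect no more than Lipschitz continuity and semiconcavity in $x$ and continuity in $m$. The integral in \eqref{ME} is then the product of a derivative which may not exist with a discontinuous vector field. This led them to a notion of weak solution, which they proved to be unique up to a function of $m$.

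It is natural to ask whether this loss of regularity is forced by the absence of idiosyncratic noise. There is a good reason to think so. However rich the family $(\sigma_k)$ is, the noise acts on the players as a smooth flow of diffeomorphisms, and a diffeomorphism moves a corner without rounding it. In the frame of this flow, each player faces a first-order Hamilton--Jacobi equation with random coefficients.

We prove that the answer is nevertheless negative. Suppose that $d\geq2$ and that the $\sigma_k$ span a dense set of vector fields. Then \eqref{ME} has a solution which, at every measure with bounded density, is continuously differentiable in $x$ and in $m$, lies in the domain of $\cL$, and satisfies the equation at every point (Definition~\ref{def} and Theorem~\ref{thm.exist}). In particular, the optimal feedback is continuous. The solution itself, and not only its gradient, is unique (Theorem~\ref{thm.unique}). Under a quantitative form of the nondegeneracy, the derivatives are H\"older continuous and $U(\cdot,m)\in C^{2,\gamma}$ for every smooth positive density $m$ (Theorem~\ref{thm.holder}). No smallness, convexity in $x$ or potential structure is assumed.

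These results have limits which we state at once. The term $\cL U$ is defined as a generator, and we do not prove that each of its four parts exists separately. The noise has to be infinite dimensional, so we claim no differentiability for the constant noise of \cite{CS}. Our strong monotonicity condition is the one of \cite{CS} with the $C^1$ norm in place of the $L^2$ norm, which still covers the usual smoothing couplings. The case $d=1$ is left open.

The proof has two steps. The first is a stability estimate, valid for any common noise. If $m$ and $m'$ have bounded densities, and $m'$ is obtained from $m$ by moving the mass of a ball of radius $r$ by at most $\ell\leq r$, then
\begin{equation}\label{intro.key}
\|U(\cdot,m)-U(\cdot,m')\|_\infty\leq C\,r^{(d-1)/2}\,\ell .
\end{equation}
The usual monotonicity argument gives only a fractional power of $\ell$. In that argument, players of the two equilibria who start at the same point exchange their strategies. We add a second exchange, between players matched by the displacement. The first-order terms of the two inequalities cancel, and the remainder is controlled by the mass of the measure $D^2_{xx}U$ in the ball, which is at most $Cr^{d-1}$.

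In the second step we use the noise. It makes $U$ differentiable when $x$ and $m$ are moved \emph{together} along any field of its Cameron--Martin space. We choose a field concentrated in a small ball around $x$. It moves the player at unit speed while, by \eqref{intro.key}, the motion of the population has almost no effect. Hence $U$ is differentiable in $x$ alone, and then in $m$ alone.

The MFG theory goes back to Lasry and Lions \cite{LL} and Huang, Malham\'e and Caines \cite{HMC}, and the master equation to Lions \cite{Lions}. In the Lasry--Lions monotone setting, global classical solutions with common noise were built by Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} and Carmona and Delarue \cite{CaDe}, using a nondegenerate idiosyncratic noise. Without it, differentiable solutions have been obtained in short time (Gangbo and \'Swi\c{e}ch \cite{GaSw}, Mayorga \cite{Ma}), or under conditions which make $U$ convex in $x$ (Lions \cite{Lions}, Gangbo and M\'esz\'aros \cite{GaMe}, Bansil, M\'esz\'aros and Mou \cite{BMM}). For nonsmooth problems there are the monotone solutions of Bertucci \cite{Be1,Be2}, developed in \cite{CS,BeMe}, and the weak solutions of Mou and Zhang \cite{MoZh}; see \cite{LLMW} for a recent comparison. The underlying MFG systems are treated in \cite{CS1,CSS}. Common noise has also been used to restore the uniqueness of equilibria, for instance in \cite{De,BCCD,DeOu}. Those works concern singularities in $m$ caused by the failure of monotonicity, rather than shocks in $x$.

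Two of our tools are borrowed. Cardaliaguet, Cirant and Porretta \cite{CCP} constructed solutions of master equations by alternating the game and the common noise. Smoothing along Cameron--Martin directions goes back to Gross \cite{Gr}, and the regularity of value functions in the directions of the noise appears in Lions \cite{Li88}.

\subsection*{Organization of the paper}
Section~1 contains the assumptions and three elementary lemmas. In section~2 we define solutions and state the results. Section~3 is about a game in discrete time, for which we prove \eqref{intro.key}. Existence and uniqueness are proved in section~4, and higher regularity in section~5.

\subsection*{Notation}
We set $\T=\R^d/\mathbb Z^d$ and identify functions and maps on $\T$ with their lifts to $\R^d$. The set of probability measures on $\T$ is $\cP$, and $\da$ and $\di$ are the Wasserstein distances of order $1$ and $\infty$. Continuity in $m$ refers to $\da$. For $M\geq1$, $\cP^M$ is the compact set of measures with a density bounded by $M$, and $\cP^\infty=\bigcup_M\cP^M$. The image of $m$ by $T$ is $T\sharp m$. For maps, $\|\cdot\|_\infty$ is the supremum over all points. Constants $C$ depend only on the data. Constants $C_M$ and moduli of continuity $\omega$ may also depend on $M$.

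\section{Preliminaries and assumptions}

\subsection*{The assumptions}
Throughout the paper, $C_0>0$ is fixed and \eqref{H}, \eqref{F} and \eqref{sigma} below are in force. The Hamiltonian belongs to $C^2(\R^d\times\T)$ and
\begin{equation}\label{H}
|D^2H|\leq C_0,\qquad D^2_{pp}H\geq C_0^{-1}I .
\end{equation}
By periodicity $D_xH$ is bounded. The Lagrangian $L(a,x)=\sup_p[-a\cdot p-H(p,x)]$ has the same properties.

The coupling satisfies, for all $m,m'\in\cP$,
\begin{equation}\label{F}
\begin{gathered}
\|F(\cdot,m)\|_{C^2}\leq C_0,\\
\|F(\cdot,m)-F(\cdot,m')\|_{C^1}^2\leq C_0\int_{\T}(F(x,m)-F(x,m'))(m-m')(dx).
\end{gathered}
\end{equation}
In particular $F$ is Lipschitz continuous for $\da$. A standard example is $F(\cdot,m)=\rho*f(\rho*m)$, with $\rho$ smooth and even and $f$ Lipschitz and nondecreasing. Another, not potential in general, is $F(x,m)=\phi(x)\cdot f(\int\phi\,dm)$, with $\phi:\T\to\R^n$ smooth and $f:\R^n\to\R^n$ Lipschitz and strongly monotone. Any $C^2$ function of $x$ may be added.

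The vector fields satisfy
\begin{equation}\label{sigma}
\sum_k\|\sigma_k\|^2_{C^4}\leq C_0 .
\end{equation}
For a square summable sequence $h$, with norm $|h|$, we write $\sigma^h=\sum_kh_k\sigma_k$, so that $\|\sigma^h\|_{C^4}\leq C|h|$. The nondegeneracy condition is that
\begin{equation}\label{N1}
\text{the linear span of the $\sigma_k$ is dense in $C(\T;\R^d)$.}
\end{equation}
Its quantitative form, which implies it, is that for some integer $K$
\begin{equation}\label{N2}
\text{every $\sigma\in C^K(\T;\R^d)$ equals $\sigma^h$ for some $h$ with $|h|\leq C_0\|\sigma\|_{C^K}$.}
\end{equation}
For example, consider the fields $c_n\cos(2\pi n\cdot x)e_i$ and $c_n\sin(2\pi n\cdot x)e_i$, with $n\in\mathbb Z^d$. They satisfy \eqref{N1} if no $c_n$ vanishes. They satisfy \eqref{sigma} and \eqref{N2} if $c_n=\ep(1+|n|)^{-K}$ with $K>4+d/2$ and any $\ep>0$.

\subsection*{The flow of the common noise}
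Let $\Phi_t$ solve $d\Phi_t=\sum_k\sigma_k(\Phi_t)dW^k_t$ with $\Phi_0=\id$, and set
$$
G_t=\sum_k\sigma_kW^k_t,\qquad P_tU(x,m)=\E\big[U(\Phi_t(x),\Phi_t\sharp m)\big].
$$
Under \eqref{sigma}, $\Phi$ is a continuous flow of $C^3$ diffeomorphisms with independent stationary increments \cite[Chapter 4]{Ku}. The process $\Phi_t(x)-x$ and its derivatives in $x$ are martingales with mean zero. The Burkholder--Davis--Gundy inequality, applied to the derivatives of order at most $3$, and the Sobolev embedding give, for $t\leq1$ and $p\geq1$,
\begin{equation}\label{flow}
\E\sup_{s\leq t}\|\Phi_s-\id\|_{C^2}^p+\E\|G_t\|^p_{C^2}\leq C_pt^{p/2},\qquad
\E\|\Phi_t-\id-G_t\|_{C^1}^p\leq C_pt^p .
\end{equation}
Hence the event
$$
\Omega_t=\Big\{\sup_{s\leq t}\|\Phi_s-\id\|_{C^2}+\|G_t\|_{C^2}\leq t^{1/4}\Big\}
$$
satisfies $\PP(\Omega_t^c)\leq C_pt^p$ for every $p$. We use it only for $t\leq t_0$, with $t_0$ a small constant.

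Given a time step $\tau$, we set $\lambda=e^{-\tau}$, $\Psi_k=\Phi_{(k+1)\tau}\circ\Phi_{k\tau}^{-1}$ and $\F_k=\sigma(\Psi_0,\dots,\Psi_{k-1})$. The $\Psi_k$ are independent copies of $\Phi_\tau$.

\subsection*{Three elementary lemmas}
The first measures, on average, how far a semiconcave function is from being differentiable.

\begin{lem}\label{lem.B}
Let $u$ be Lipschitz continuous and semiconcave with constant $\Lambda$ and, for a.e. $x$, set $E_\ell[u](x)=\sup_{|z|\leq\ell}|u(x+z)-u(x)-Du(x)\cdot z|$. If $\ell\leq r\leq2\sqrt d$, then
$$
\int_{B_r(x_0)}E_\ell[u]\,dx\leq C\Lambda\,\ell^2r^{d-1}.
$$
\end{lem}

\begin{proof}
The function $\varphi=\frac\Lambda2|\cdot-x_0|^2-u+u(x_0)$ is convex. Let $A$ be the operator of averaging over balls of radius $2\ell$. The map $z\mapsto\varphi(x+z)-\varphi(x)-D\varphi(x)\cdot z$ is convex and nonnegative, so its supremum on $B_\ell$ is at most $2^d$ times its mean on $B_{2\ell}$. Thus $E_\ell[u]\leq2^d(A\varphi-\varphi)+\Lambda\ell^2$.

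Let $\chi\geq0$ equal $1$ on $B_r(x_0)$ and vanish outside $B_{2r}(x_0)$, with $|D^2\chi|\leq Cr^{-2}$. Since $A\varphi\geq\varphi$, and $|\varphi|\leq C\Lambda r$ on $B_{4r}(x_0)$,
\[
\int_{B_r(x_0)}(A\varphi-\varphi)\leq\int\chi\,(A\varphi-\varphi)=\int\varphi\,(A\chi-\chi)\leq C\Lambda r\,\ell^2r^{-2}\,r^d .\qedhere
\]
\end{proof}

The second describes one step of optimal control. In this lemma and the next, constants also depend on $\Lambda$.

\begin{lem}\label{lem.step}
Let $V:\T\to\R$ be Lipschitz continuous and semiconcave with constant $\Lambda$, and let $\tau$ be small. Let $\sa(x)$ be a Borel selection of minimizers of $a\mapsto\tau L(a,x)+V(x+\tau a)$, and set $T=\id+\tau\sa$. Then, for every $x$, $V$ is differentiable at $T(x)$ and
\begin{equation}\label{foc}
\sa(x)=-D_pH(DV(T(x)),x),\qquad |\sa(x)|\leq C .
\end{equation}
The minimizer is unique for a.e. $x$, and $|T^{-1}(B)|\leq(1+C\tau)|B|$ for all Borel sets $B\subset\T$.
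\end{lem}

\begin{proof}
If $a$ is a minimizer, $V$ is touched from below at $y=x+\tau a$ by a function whose Hessian is bounded by $C/\tau$. Hence $V$ is differentiable at $y$, $DV(y)=-D_aL(a,x)$, which is \eqref{foc}, and
\begin{equation}\label{pinch}
|V(y')-V(y)-DV(y)\cdot(y'-y)|\leq C\tau^{-1}|y'-y|^2\quad\text{for all }y'.
\end{equation}
The minimum value is Lipschitz continuous in $x$. Where it is differentiable, its gradient is $-D_aL(a,x)+\tau D_xL(a,x)$, and for small $\tau$ this determines $a$.

Let $\Gamma$ be the closed set of all the points $y$ obtained above. By \eqref{pinch}, $DV$ is Lipschitz continuous on $\Gamma$. So the relation $x=y+\tau D_pH(DV(y),x)$ defines a Lipschitz map $x=S(y)$ on $\Gamma$, with $S\circ T=\id$. At a.e. $y\in\Gamma$, $V$ is twice differentiable and
$$
(I-\tau D^2_{px}H)\,DS=I+\tau D^2_{pp}H\,D^2V .
$$
Minimality gives $\tau D^2V\geq-D^2_{aa}L=-(D^2_{pp}H)^{-1}$, while $D^2V\leq\Lambda I$. The eigenvalues of the right-hand side thus lie in $[0,1+C\tau]$, and $|\det DS|\leq1+C\tau$. Since $T^{-1}(B)\subset S(B\cap\Gamma)$, the area formula concludes the proof.
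\end{proof}

The third compares a controlled population with one which is only carried by the noise.

\begin{lem}\label{lem.traj}
Let $T_k=\id+\tau\sa_k$ be random maps as in Lemma~\ref{lem.step}. Set $X_0=\id$, $X_{k+1}=\Psi_k\circ T_k\circ X_k$ and $m_k=X_k\sharp m$, where $m\in\cP^M$. For every $t$ there is an a.s. finite random variable $R_t$, independent of the choice of $\tau$, $m$ and the $T_k$, such that $m_k\leq R_tM$ for $k\tau\leq t$. If $t\leq t_0$, then on $\Omega_t$ we have $R_t\leq C$ and
\begin{equation}\label{traj}
\Big\|X_k-\Phi_{k\tau}-\tau\sum_{j<k}\sa_j\circ X_j\Big\|_\infty\leq Ct^{5/4}\qquad\text{for }k\tau\leq t .
\end{equation}
\end{lem}

\begin{proof}
Let $\rho_s=\det D\Phi_s^{-1}$ be the density of $\Phi_s\sharp dx$, and $N_t=1+\sup_{s\leq t}\|\log\rho_s\|_{C^1}$. Suppose that $m_k\leq M_k\rho_{k\tau}$. Lemma~\ref{lem.step} gives
$$
T_k\sharp m_k\leq(1+C\tau)M_k\sup_{|z|\leq C\tau}\rho_{k\tau}(\cdot+z)\leq e^{CN_t\tau}M_k\,\rho_{k\tau},
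$$
and therefore $m_{k+1}\leq e^{CN_t\tau}M_k\,\rho_{(k+1)\tau}$. We can take $R_t=e^{C(1+t)N_t}$.

Next, $Y_j=\Phi_{j\tau}^{-1}\circ X_j$ satisfies $Y_{j+1}=\Phi_{j\tau}^{-1}\circ T_j\circ X_j$. On $\Omega_t$ this yields $Y_{j+1}-Y_j=\tau\,\sa_j\circ X_j+O(\tau t^{1/4})$. Summing over $j$ and applying $\Phi_{k\tau}$ gives \eqref{traj}.
\end{proof}

\section{The notion of solution and the main results}

\subsection*{The notion of $C^1$ solution}
We treat the derivative in $m$ as a vector measure $\nabla_mU(x,m)$ on $\T$. For smooth $U$, it is $D_mU(x,m,y)m(dy)$.

\begin{defn}\label{def}
Let $U\in C(\T\times\cP)$ be Lipschitz continuous and semiconcave in $x$, uniformly in $m$. We say that $U$ is a $C^1$ solution of \eqref{ME} if, for every $M$, the following hold on $\T\times\cP^M$.

(i) $D_xU$ exists and is continuous, and $U$ is Lipschitz continuous in $m$ for $\di$.

(ii) There is a weakly-$\star$ continuous family of finite vector measures $\nabla_mU(x,m)$ such that, for every $\sigma\in C^1(\T;\R^d)$ and uniformly in $(x,m)$,
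$$
U(x,(\id+\ell\sigma)\sharp m)=U(x,m)+\ell\,\langle\nabla_mU(x,m),\sigma\rangle+o(\ell).
$$

(iii) As $t\to0$, $t^{-1}(P_tU-U)$ converges uniformly. Its limit is denoted by $\cL U$.

(iv) At every point,
$$
U-\cL U+H(D_xU,x)+\big\langle\nabla_mU(x,m),D_pH(D_xU(\cdot,m),\cdot)\big\rangle=F(x,m).
$$
\end{defn}

Each term in (iv) is continuous on $\T\times\cP^M$. By It\^o's formula, a classical solution of \eqref{ME} with continuous derivatives is a $C^1$ solution. The derivative of $U$ when $x$ and $m$ move together is the vector measure
$$
Z(x,m)=D_xU(x,m)\,\delta_x+\nabla_mU(x,m).
$$

\begin{lem}\label{lem.taylor}
Let $U$ satisfy (i) and (ii), and let $\cS$ be a compact subset of $C(\T;\R^d)$. There is a modulus $\omega$ such that, if $\sigma\in\cS$, $\ell>0$, $T$ is a Borel map and $m,T\sharp m\in\cP^M$, then
$$
|U(T(x),T\sharp m)-U(x,m)-\ell\langle Z(x,m),\sigma\rangle|\leq C_M\|T-\id-\ell\sigma\|_\infty+\ell\,\omega(\ell).
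$$
\end{lem}

\begin{proof}
By (i), the total variation of $Z$ is at most $C_M$. Given $\ep>0$, choose finitely many smooth fields so that each $\sigma\in\cS$ is within $\ep$ of one of them, say $\sigma'$. For small $\ell$, $(\id+\ell\sigma')\sharp m\in\cP^{2M}$. Replacing $T$ by $\id+\ell\sigma'$ and $\sigma$ by $\sigma'$ changes the left-hand side by at most $C_M(\|T-\id-\ell\sigma\|_\infty+\ep\ell)$. What remains is $o(\ell)$ uniformly, by (i) and (ii).
\end{proof}

\subsection*{The results}

\begin{thm}\label{thm.exist}
Assume $d\geq2$ and \eqref{N1}. Then \eqref{ME} has a $C^1$ solution.
\end{thm}

\begin{thm}\label{thm.unique}
Equation \eqref{ME} has at most one $C^1$ solution. It is the uniform limit, as $\tau\to0$, of the equilibrium values $U^\tau$ of the games of section~3.
\end{thm}

\begin{thm}\label{thm.holder}
Assume $d\geq2$ and \eqref{N2}, and let $U$ be the $C^1$ solution of \eqref{ME}. There is $\gamma\in(0,1)$, depending only on $d$ and $K$, with the following properties.

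(a) For every $M$, the functions $D_xU$ and $\cL U$, and $\langle\nabla_mU,\sigma\rangle$ for $\sigma\in C^1(\T;\R^d)$, are $\gamma$-H\"older continuous on $\T\times\cP^M$.

(b) If $m$ has a smooth positive density, then $U(\cdot,m)\in C^{2,\gamma}(\T)$.
\end{thm}

\section{The game in discrete time}

This section uses neither \eqref{N1} nor $d\geq2$. The step $\tau$ is small, and no constant depends on it.

\subsection*{The problem of a single player}
A control is an $(\F_k)$-adapted sequence $a=(a_k)$ in $\R^d$. It generates the trajectory
$$
X_0=x,\qquad X_{k+1}=\Psi_k(X_k+\tau a_k).
$$
A cost is an adapted sequence $g=(g_k)$ of functions with $\|g_k\|_{C^2}\leq C_0$. For a horizon $n\leq\infty$ we set
$$
J_n^g(x,a)=\E\sum_{k<n}\tau\lambda^k\big[L(a_k,X_k)+g_k(X_k)\big],\qquad
\|g\|^2=\E\sum_{k<n}\tau\lambda^k\|g_k\|_{C^1}^2 .
$$
The next lemma transfers a control to another initial point.

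\begin{lem}\label{lem.shift}
Suppose that $J_n^g(x,a)\leq J_n^g(x,0)$. There are a vector $q$, with $|q|\leq C$, and controls $a^{(z)}$ for $|z|\leq\sqrt d$, with $a^{(z)}_0=a_0$, such that, for every cost $g'$,
\begin{equation}\label{shift}
J_n^{g'}(x+z,a^{(z)})\leq J_n^{g'}(x,a)+q\cdot z+C\|g-g'\|\,|z|+C|z|^2 .
\end{equation}
\end{lem}

\begin{proof}
The coercivity of $L$ gives $\E\sum_{k<n}\tau\lambda^k|a_k|^2\leq C$. Fix $\kappa>0$. We define $a^{(z)}$ and its trajectory $X^{(z)}$ from $x+z$, lifted to $\R^d$, by
$$
a_0^{(z)}=a_0,\qquad a^{(z)}_k=a_k-\kappa(X^{(z)}_k-X_k)\quad\text{for }k\geq1 .
$$
Set $\theta_0=1$ and $\theta_k=1-\kappa\tau$ for $k\geq1$. Then $\xi_k=D_zX_k^{(z)}$ and $\zeta_k=D_z^2X^{(z)}_k$ satisfy
$$
\xi_{k+1}=\theta_kD\Psi_k\,\xi_k,\qquad\zeta_{k+1}=\theta_kD\Psi_k\,\zeta_k+\theta_k^2D^2\Psi_k(\xi_k,\xi_k),
$$
the derivatives of $\Psi_k$ being taken at an $\F_k$-measurable point. Since $D\Psi_k-I$ and $D^2\Psi_k$ have mean zero, \eqref{flow} yields
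$$
\E|\xi_{k+1}|^4\leq\theta_k^4(1+C\tau)\E|\xi_k|^4,\qquad
\E|\zeta_{k+1}|^2\leq\theta_k^2(1+C\tau)\E|\zeta_k|^2+C\tau\,\E|\xi_k|^4 .
$$
If $\kappa$ is a large constant and $\kappa\tau\leq1$, it follows that $\E|\xi_k|^4+\E|\zeta_k|^2\leq C$ for all $k$ and $z$.

Recall that $D^2L$ and $D_xL$ are bounded and $|D_aL|\leq C(1+|a|)$. Hence $j^{g'}(z)=J^{g'}_n(x+z,a^{(z)})$ has a gradient which is bounded and Lipschitz continuous, with constant $C$. Moreover,
$$
|Dj^{g'}(0)-Dj^g(0)|\leq\E\sum_{k<n}\tau\lambda^k\|Dg'_k-Dg_k\|_\infty|\xi_k|\leq C\|g-g'\| .
$$
So \eqref{shift} holds with $q=Dj^g(0)$.
\end{proof}

Suppose that $u(x)=\min_aJ_n^g(x,a)$ is attained for every $x$. Taking $g'=g$ shows that $u$ is Lipschitz continuous and semiconcave with constant $C$, and that $q=Du(x)$ if $a$ is optimal and $u$ is differentiable at $x$. The same holds if the minimum is restricted to controls with $a_0=0$.

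A strategy is a family of controls $(a^x)_{x\in\T}$ which is jointly measurable in $x$ and in the noise. Together with an initial measure $m$, it generates trajectories $X_k(x)$, measures $m_k=X_k\sharp m$ and the cost $g_k=F(\cdot,m_k)$. Given a second strategy and initial measure, marked by primes, we set
$$
w(x)=J_n^{g'}(x,a^x)-J_n^g(x,a^x),\qquad w'(x)=J_n^{g}(x,a'^x)-J_n^{g'}(x,a'^x).
$$
Then $|w|+|w'|\leq C\|g-g'\|$ and, by \eqref{F},
\begin{equation}\label{mono}
C_0^{-1}\|g-g'\|^2\leq\E\sum_{k<n}\tau\lambda^k\int(g_k-g_k')\,d(m_k-m_k')=-\int w\,dm-\int w'\,dm' .
\end{equation}
The following is the classical argument of Lasry and Lions \cite{LL}.

\begin{lem}\label{lem.LL}
In this setting, let $u$ and $u'$ be Lipschitz functions such that, for all $x$,
$$
J_n^g(x,a^x)-\eta\leq u(x)\leq J_n^g(x,a'^x)+\eta,\qquad J_n^{g'}(x,a'^x)-\eta\leq u'(x)\leq J_n^{g'}(x,a^x)+\eta .
$$
Then $\|u-u'\|_\infty\leq2\eta+C\big(\eta+{\rm Lip}(u-u')\,\da(m,m')\big)^{1/2}$.
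\end{lem}

\begin{proof}
We have $u'-u\leq w+2\eta$ and $u-u'\leq w'+2\eta$. Hence $\|u-u'\|_\infty\leq2\eta+C\|g-g'\|$, and the right-hand side of \eqref{mono} is at most $\int(u-u')\,d(m-m')+4\eta$.
\end{proof}

\subsection*{The construction of an equilibrium}

\begin{prop}\label{prop.discrete}
There is a function $U^\tau$ on $\T\times\cP$ such that $U^\tau$ and $V^\tau=\lambda P_\tau U^\tau$ are bounded, Lipschitz continuous and semiconcave in $x$, and $\frac12$-H\"older continuous for $\da$, all with constant $C$. Moreover, there are Borel maps $\sa(x,m)$ and $\mu(m)$, defined for $m\in\cP^\infty$, such that
\begin{equation}\label{bellman}
\begin{gathered}
U^\tau(x,m)=\tau F(x,m)+\min_a\big[\tau L(a,x)+V^\tau(x+\tau a,\mu(m))\big],\\
\text{the minimum is attained at }\sa(x,m),\qquad\mu(m)=(\id+\tau\sa(\cdot,m))\sharp m .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
We start from $U_0=0$ and argue by induction. Suppose that $U_n$ and $V_n=\lambda P_\tau U_n$ have the stated regularity. For $\mu\in\cP$, let $T^\mu$ be the map of Lemma~\ref{lem.step} for $V_n(\cdot,\mu)$, chosen jointly Borel in $(x,\mu)$. Minimizers are a.e. unique, so $T^{\mu_j}\to T^\mu$ a.e. when $\mu_j\to\mu$. Hence $(m,\mu)\mapsto T^\mu\sharp m$ is continuous on $\cP^M\times\cP$. By Schauder's theorem, the equation $\mu=T^\mu\sharp m$ has a solution for each $m\in\cP^M$. The set of such pairs $(m,\mu)$ is compact, so there is a Borel selection $\mu_n(m)$ on $\cP^\infty$. We define $U_{n+1}$ and $\sa_n$ by \eqref{bellman}, with $V_n$ and $\mu_n$ on the right-hand side.

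Starting from $m\in\cP^\infty$, let all players use the feedback $\sa_{n-k}(\cdot,m_k)$ at step $k\leq n$, and $0$ afterwards. This defines a bounded strategy $(a^x)$, measures $m_{k+1}=\Psi_k\sharp\mu_{n-k}(m_k)\in\cP^\infty$ and a cost $g$. For any control $a$ with trajectory $X$, and $k\leq n$,
$$
U_{n+1-k}(X_k,m_k)\leq\tau\big[L(a_k,X_k)+g_k(X_k)\big]+\lambda\,\E\big[U_{n-k}(X_{k+1},m_{k+1})\,\big|\,\F_k\big],
$$
with equality for $a^x$. Summing gives
\begin{equation}\label{verif}
U_{n+1}(x,m)=J^g_{n+1}(x,a^x)=\min_aJ^g_{n+1}(x,a).
\end{equation}
Lemma~\ref{lem.shift}, and Lemma~\ref{lem.LL} with $\eta=0$, give the regularity of $U_{n+1}$, with constants independent of $n$. In particular $U_{n+1}$ extends to $\T\times\cP$.

In the same way, for $\mu\in\cP^\infty$, $V_{n+1}(x,\mu)+\tau L(0,x)$ is the minimum of $J^{g}_{n+2}(x,a)$ over the controls with $a_0=0$. Here $g_0=0$, and $(g_k)_{k\geq1}$ is generated by the above strategy started at step $1$ from $\Psi_0\sharp\mu$. So $V_{n+1}$ is Lipschitz continuous and semiconcave in $x$, again with constants independent of $n$. Its H\"older continuity follows from that of $U_{n+1}$ and \eqref{flow}. This completes the induction.

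The strategies are bounded, so \eqref{verif} allows us to apply Lemma~\ref{lem.LL} to $U_n$ and $U_{n'}$, for $n'\geq n$, with infinite horizon, $m=m'$ and $\eta=C\lambda^n$. Thus $U_n$ converges uniformly to some $U^\tau$. If $m\in\cP^M$, any limit point $\mu$ of $\mu_n(m)$ satisfies \eqref{bellman}, by the a.e. uniqueness of minimizers. The set of pairs $(m,\mu)\in\cP^M\times\cP$ satisfying \eqref{bellman} is compact, and we take a Borel selection once more.
\end{proof}

We call \emph{the equilibrium from $m$} the strategy $(a^x)$ given by the feedback $\sa(\cdot,m_k)$. As in \eqref{verif},
\begin{equation}\label{value}
U^\tau(x,m)=J^g_\infty(x,a^x)=\min_aJ^g_\infty(x,a)
\end{equation}
and, for every $n$,
\begin{equation}\label{dpp}
U^\tau(x,m)=J^g_n(x,a^x)+\lambda^n\,\E\big[U^\tau(X_n(x),m_n)\big].
\end{equation}

\subsection*{The key estimate}
We now prove \eqref{intro.key}.

\begin{prop}\label{prop.key}
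Let $m,m'\in\cP^M$ and $\ell\leq r\leq\sqrt d$. Suppose that there is a probability measure $\pi(dx,dz)$ on $\T\times\R^d$ under which $x$ has law $m$, $x+z$ has law $m'$, $|z|\leq\ell$, and $z=0$ unless $x\in B_r(x_0)$. Then
\begin{equation}\label{key}
\|U^\tau(\cdot,m)-U^\tau(\cdot,m')\|_\infty\leq C\sqrt M\,r^{(d-1)/2}\,\ell .
\end{equation}
In particular, for all $m,m'\in\cP^M$,
\begin{equation}\label{lip}
\|U^\tau(\cdot,m)-U^\tau(\cdot,m')\|_\infty\leq C\sqrt M\,\di(m,m').
\end{equation}
\end{prop}

\begin{proof}
Consider the equilibria from $m$ and $m'$. Write $u=U^\tau(\cdot,m)$, $u'=U^\tau(\cdot,m')$ and $x'=x+z$, and set $e(z)=C\|g-g'\||z|+C|z|^2$. Since $m$ and $m'$ have densities, $Du(x)$ and $Du'(x')$ exist $\pi$-a.e.

We use the control $a^x$ against the cost $g'$ twice: from $x$, and from $x'$ after the transfer of Lemma~\ref{lem.shift}. By \eqref{value},
$$
u'(x)\leq u(x)+w(x),\qquad u'(x')\leq u(x)+w(x)+Du(x)\cdot z+e(z).
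$$
Adding these, we get
$$
u'(x)+u'(x')\leq u(x)+u(x')+2w(x)+\big[u(x)+Du(x)\cdot z-u(x')\big]+e(z).
$$
Exchanging the two equilibria,
$$
u(x)+u(x')\leq u'(x)+u'(x')+2w'(x')+\big[u'(x')-Du'(x')\cdot z-u'(x)\big]+e(z).
$$
The sum of the last two inequalities gives
$$
-2w(x)-2w'(x')\leq{\bf 1}_{\{z\neq0\}}\big(E_\ell[u](x)+E_\ell[u'](x')\big)+2e(z).
$$
If $z\neq0$, then $x,x'\in B_{2r}(x_0)$. We integrate against $\pi$ and use \eqref{mono}, Lemma~\ref{lem.B} and Young's inequality to find
$$
\|g-g'\|^2\leq CM\ell^2r^{d-1}+C\int|z|^2d\pi\leq CM\ell^2r^{d-1}.
$$
Since $\|u-u'\|_\infty\leq C\|g-g'\|$, this is \eqref{key}. The choice $r=\sqrt d$ gives \eqref{lip}.
\end{proof}

It follows that the controls can be neglected over a short time. Indeed, let $m\in\cP^M$ and $t=n\tau\leq t_0$. By Lemma~\ref{lem.traj}, on $\Omega_t$ the measures $m_n$ and $\Phi_t\sharp m$ belong to $\cP^{CM}$, and $\|X_n-\Phi_t\|_\infty\leq Ct$. Hence \eqref{dpp} and \eqref{lip} give
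\begin{equation}\label{freeze}
|P_tU^\tau-U^\tau|\leq C_M\,t\qquad\text{on }\T\times\cP^M .
\end{equation}

\section{The well-posedness of the master equation}

By Proposition~\ref{prop.discrete}, $U^\tau$ converges uniformly on $\T\times\cP$ along a sequence of dyadic steps $\tau\to0$. Let $U$ be the limit. It has the regularity stated in that proposition, and satisfies \eqref{key} and \eqref{lip}. By continuity in $t$, it satisfies \eqref{freeze} for all $t\leq t_0$.

\subsection*{The differentiability along the noise}
For fixed $(x,m)\in\T\times\cP^M$ and a vector field $\psi$, we write
$$
\bU(\psi)=U\big(x+\psi(x),(\id+\psi)\sharp m\big).
$$
If $\|D\psi\|_\infty\leq1/2$, then $(\id+\psi)\sharp m\in\cP^{2^dM}$. So \eqref{lip} implies
\begin{equation}\label{lipbar}
|\bU(\psi)-\bU(\psi')|\leq C_M\|\psi-\psi'\|_\infty\qquad\text{if }\|D\psi\|_\infty,\|D\psi'\|_\infty\leq1/2 .
\end{equation}

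\begin{lem}\label{lem.smooth}
For each $(x,m)\in\T\times\cP^M$ there is a square summable sequence $p(x,m)$ such that
\begin{equation}\label{horizontal}
|\bU(\sigma^h)-\bU(0)-p(x,m)\cdot h|\leq C_M|h|^{4/3}\qquad\text{for }|h|\leq t_0^{3/4}.
\end{equation}
Moreover, $p$ is $\frac18$-H\"older continuous on $\T\times\cP^M$.
\end{lem}

\begin{proof}
Let $t\leq t_0$ and $|h|\leq\sqrt t$. We write
\begin{equation}\label{rho}
\Phi_t\circ(\id+\sigma^h)=\id+\sigma^h+G_t+\rho,\qquad\rho=(\Phi_t-\id)\circ(\id+\sigma^h)-G_t .
\end{equation}
The field $\rho$ has mean zero and, by \eqref{flow}, $\E\|\rho\|^s_{C^1}\leq C_st^s$ for all $s\geq1$. We apply \eqref{freeze} at the image of $(x,m)$ by $\id+\sigma^h$, and then \eqref{lipbar} on $\Omega_t$. This gives
$$
\bU(\sigma^h)=\E\big[\bU(\sigma^h+G_t+\rho)\big]+O(t)=\phi_t(h)+O(t),\qquad\text{where }\phi_t(h)=\E\big[\bU(\sigma^h+G_t)\big].
$$
By the Cameron--Martin formula,
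\begin{equation}\label{CM}
\phi_t(h)=\bU(0)+\E\Big[\big(\bU(G_t)-\bU(0)\big)\exp\Big(\frac{h\cdot W_t}t-\frac{|h|^2}{2t}\Big)\Big].
\end{equation}
The first factor in the expectation has $L^2$ norm at most $C_M\sqrt t$, by \eqref{lipbar}. The exponential differs from $1+h\cdot W_t/t$ by at most $C|h|^2/t$ in $L^2$. Also $\phi_t(0)=\bU(0)+O(t)$. Therefore
$$
|\bU(\sigma^h)-\bU(0)-p_t\cdot h|\leq C_M\big(t+|h|^2t^{-1/2}\big),\qquad p_t=t^{-1}\E\big[(\bU(G_t)-\bU(0))W_t\big],
$$
and $p_t$ is square summable by Bessel's inequality.

The right-hand side is at most $C_Mt$ when $|h|\leq t^{3/4}$. It follows that $|p_t-p_{t'}|\leq C_Mt^{1/4}$ for $t'\in[t/2,t]$. Hence $p_t$ has a limit $p$, with $|p_t-p|\leq C_Mt^{1/4}$. Taking $t=|h|^{4/3}$ gives \eqref{horizontal}.

Finally, consider two points of $\T\times\cP^M$ at distance $\delta$. The corresponding values of $\bU(\sigma^h)$ differ by at most $C\delta^{1/2}$. By \eqref{horizontal}, the values of $p$ differ by at most $C_M(\delta^{1/2}/s+s^{1/3})$ for every $s\leq t_0^{3/4}$. We choose $s$ of order $\delta^{3/8}$.
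\end{proof}

\subsection*{The existence of $C^1$ solutions}

\begin{proof}[The proof of Theorem~\ref{thm.exist}]
We check that $U$ satisfies Definition~\ref{def}.

\smallskip
\emph{Step 1: the joint derivative.} By \eqref{lipbar} and \eqref{horizontal}, $|p(x,m)\cdot h|\leq C_M\|\sigma^h\|_\infty$. In view of \eqref{N1}, there is a unique vector measure $Z(x,m)$ such that $\langle Z(x,m),\sigma^h\rangle=p(x,m)\cdot h$ for all $h$. Its total variation is at most $C_M$. Since $p$ is continuous, $Z$ is weakly-$\star$ continuous on $\T\times\cP^M$. Any $\sigma\in C^1(\T;\R^d)$ is a uniform limit of fields $\sigma^h$, so \eqref{lipbar} and \eqref{horizontal} give
\begin{equation}\label{joint}
\bU(\ell\sigma)=\bU(0)+\ell\langle Z(x,m),\sigma\rangle+o(\ell)\qquad\text{uniformly on }\T\times\cP^M .
\end{equation}

\smallskip
\emph{Step 2: there are no shocks.} Fix $(x,m)\in\T\times\cP^M$, a unit vector $e$ and $r<1/4$. Let $\chi$ be smooth and supported in $B_1$, with $0\leq\chi\leq\chi(0)=1$, and set $\sigma=\chi((\cdot-x)/r)\,e$. If $\ell/r$ is small, then $(\id\pm\ell\sigma)\sharp m\in\cP^{2M}$, and \eqref{key} yields
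$$
|\bU(\pm\ell\sigma)-U(x\pm\ell e,m)|\leq C_M\,r^{(d-1)/2}\ell .
$$
Therefore
\begin{equation}\label{second}
\begin{split}
&|U(x+\ell e,m)+U(x-\ell e,m)-2U(x,m)|\\
&\qquad\leq C_M\,r^{(d-1)/2}\ell+|\bU(\ell\sigma)+\bU(-\ell\sigma)-2\bU(0)| .
\end{split}
\end{equation}
The last term is $o(\ell)$ by \eqref{joint}. Since $d\geq2$ and $r$ is arbitrary, the left-hand side is $o(\ell)$.

Thus the superdifferential of the semiconcave function $U(\cdot,m)$ at $x$ is a single point, and $D_xU(x,m)$ exists. It is continuous on $\T\times\cP^M$, because supergradients of uniformly semiconcave functions are stable under uniform convergence. With \eqref{lip}, this proves (i). Property (ii) follows from \eqref{joint}, with $\nabla_mU=Z-D_xU\,\delta_x$.

\smallskip
\emph{Step 3: the equation.} Set $b(x,m)=-D_pH(D_xU(x,m),x)$. The set $\cS=\{b(\cdot,m):m\in\cP^M\}$ is compact in $C(\T;\R^d)$. Fix a dyadic $t\leq t_0$, put $n=t/\tau$, and consider the equilibrium from $m\in\cP^M$. Below, $o(1)$ tends to $0$ with $\tau$ for fixed $t$, uniformly in the other variables.

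The functions $V^\tau$ are uniformly semiconcave and converge uniformly to $U$, and $D_xU$ is uniformly continuous on $\T\times\cP^{CM}$. So $D_xV^\tau=D_xU+o(1)$ at all the points of this set where $D_xV^\tau$ exists. On $\Omega_t$, Lemma~\ref{lem.traj} shows that $m_k,\mu(m_k)\in\cP^{CM}$ and $\|X_k-\id\|_\infty\leq Ct^{1/4}$ for $k\leq n$. By \eqref{foc},
$$
\|\sa(X_k(\cdot),m_k)-b(\cdot,m)\|_\infty\leq\omega(t)+o(1)\qquad\text{on }\Omega_t .
$$
This has two consequences. First,
$$
J_n^g(x,a^x)=t\big[L(b(x,m),x)+F(x,m)\big]+O(t\omega(t))+o(1).
$$
Second, by \eqref{traj}, the map $T=X_n\circ\Phi_t^{-1}$ satisfies $\|T-\id-t\,b(\cdot,m)\|_\infty\leq t\omega(t)+o(1)$ on $\Omega_t$. We apply Lemma~\ref{lem.taylor} at $(\Phi_t(x),\Phi_t\sharp m)$ and use the continuity of $Z$ to get, on $\Omega_t$,
$$
U(X_n(x),m_n)=U(\Phi_t(x),\Phi_t\sharp m)+t\langle Z(x,m),b(\cdot,m)\rangle+O(t\omega(t))+o(1).
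$$

We insert both expansions in \eqref{dpp} and let $\tau\to0$. Since $e^{-t}P_tU=P_tU-tU+O(t^2)$ by \eqref{freeze}, we obtain
\begin{equation}\label{expansion}
\big|P_tU-U-t\big(U-F-L(b,x)-\langle Z,b(\cdot,m)\rangle\big)\big|\leq t\,\omega(t)\qquad\text{on }\T\times\cP^M .
\end{equation}
By continuity this holds for all $t\leq t_0$, which proves (iii). Finally, $L(b,x)+b\cdot D_xU=-H(D_xU,x)$, and (iv) follows.
\end{proof}

\subsection*{The uniqueness of the $C^1$ solution}

\begin{proof}[The proof of Theorem~\ref{thm.unique}]
Let $\tU$ be a $C^1$ solution. Constants may now depend on $\tU$. We show that $\tU$ generates an approximate equilibrium of the game with step $\tau$.

Let $\tilde\sa(x,m)$ be a Borel selection of minimizers of $\tau L(a,x)+\tU(x+\tau a,m)$, and set $\tilde\mu(m)=(\id+\tau\tilde\sa(\cdot,m))\sharp m$. Let $C_1$ bound $\sa$ and $\tilde\sa$. By \eqref{foc}, $\tilde\sa\to-D_pH(D_x\tU,x)$ uniformly on $\T\times\cP^M$ as $\tau\to0$. Consider
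$$
\mathcal R(x,m,a)=\tau L(a,x)+\tau F(x,m)+\lambda P_\tau\tU(x+\tau a,\tilde\mu(m))-\tU(x,m).
$$
Property (iii), Lemma~\ref{lem.taylor} and property (iv) give, uniformly for $m\in\cP^M$ and $|a|\leq C_1$,
$$
\mathcal R(x,m,a)=\tau\big[L(a,x)+a\cdot D_x\tU(x,m)+H(D_x\tU(x,m),x)\big]+o(\tau).
$$
Hence $\mathcal R\geq-\tau\omega(\tau)$, and $\mathcal R\leq\tau\omega(\tau)$ when $a=\tilde\sa(x,m)$.

Fix $m\in\cP^\infty$. Let $(\tilde a^x)$ be the strategy given by the feedback $\tilde\sa$, with measures $\tilde m_k$ and cost $\tilde g$. Fix $t$ and $M$, and let $N$ be the first $k$ such that $k\tau\geq t$ or $\tilde m_k\notin\cP^M$. For any control $a$ bounded by $C_1$, with trajectory $X$, a telescoping sum gives
$$
J^{\tilde g}_\infty(x,a)-\tU(x,m)=\E\sum_{k<N}\lambda^k\mathcal R(X_k,\tilde m_k,a_k)+O\big(\E\lambda^N\big).
$$
By Lemma~\ref{lem.traj}, $\E\lambda^N\leq e^{-t}+\PP(R_t\|m\|_\infty>M)$. We let $\tau\to0$, then $M\to\infty$, and then $t\to\infty$. It follows that there are numbers $\eta_\tau\to0$ such that, for all $x$ and all such controls,
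$$
J_\infty^{\tilde g}(x,\tilde a^x)-\eta_\tau\leq\tU(x,m)\leq J_\infty^{\tilde g}(x,a)+\eta_\tau .
$$
Lemma~\ref{lem.LL} and \eqref{value} now show that $U^\tau(\cdot,m)\to\tU(\cdot,m)$. Since $\cP^\infty$ is dense and the $U^\tau$ are equicontinuous, $U^\tau\to\tU$ uniformly on $\T\times\cP$. In particular, $\tU$ is unique.
\end{proof}

\section{Higher regularity}

\begin{proof}[The proof of Theorem~\ref{thm.holder}]
Below, $\gamma\in(0,1)$ depends only on $d$ and $K$, and may decrease from line to line.

\smallskip
\emph{Step 1: H\"older estimates.} By \eqref{N2}, the field in \eqref{second} equals $\sigma^h$ with $|h|\leq Cr^{-K}$. By \eqref{horizontal}, the right-hand side of \eqref{second} is then at most
$$
C_M\big(r^{(d-1)/2}\ell+(\ell r^{-K})^{4/3}\big),
$$
provided that $\ell r^{-K}$ is small. We choose $r$ so that $\ell=r^{4K+3(d-1)/2}$ and find
$$
\|U(\cdot,m)\|_{C^{1,\alpha}}\leq C_M\quad\text{for }m\in\cP^M,\qquad\alpha=\frac{d-1}{8K+3(d-1)} .
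$$
Since $U$ is H\"older continuous in $m$, interpolation shows that $D_xU$ is H\"older continuous on $\T\times\cP^M$.

Let $\|\sigma\|_{C^\alpha}\leq1$. Its mollification at scale $s$ is within $Cs^\alpha$ of $\sigma$, and equals $\sigma^h$ with $|h|\leq Cs^{-K}$. By Lemma~\ref{lem.smooth}, the values of $\langle Z,\sigma\rangle$ at two points of $\T\times\cP^M$ at distance $\delta$ differ by at most $C_M(s^\alpha+s^{-K}\delta^{1/8})$. Hence $\langle Z,\sigma\rangle$ is $\gamma$-H\"older continuous, uniformly in such $\sigma$. Together with the equation, this proves (a).

The same mollification, with \eqref{horizontal}, shows that Lemma~\ref{lem.taylor} holds with $\omega(\ell)=C_M\ell^\gamma$ when $\cS$ is bounded in $C^\alpha$. All the moduli used to derive \eqref{expansion} are thus powers, and
\begin{equation}\label{expansion2}
|P_tU-U-t\,\cL U|\leq C_M\,t^{1+\gamma}\qquad\text{on }\T\times\cP^M .
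\end{equation}

\smallskip
\emph{Step 2: an improved approximation.} We return to the proof of Lemma~\ref{lem.smooth} and claim that
\begin{equation}\label{improved}
\bU(\sigma^h)=\phi_t(h)-t\,\cL U(x,m)+O(t^{1+\gamma})\qquad\text{for }|h|\leq\sqrt t .
\end{equation}
Let $\psi=\sigma^h+G_t$ and let $\rho$ be as in \eqref{rho}. By \eqref{expansion2} and (a),
$$
\bU(\sigma^h)=\E\big[\bU(\psi+\rho)\big]-t\,\cL U(x,m)+O(t^{1+\gamma}).
$$
Put $\ell=t^{1-\ep}$, with $\ep>0$. The complement of the event $A=\Omega_t\cap\{\|\rho\|_{C^1}\leq\ell\}$ has probability $O(t^s)$ for every $s$. On $A$ we apply Lemma~\ref{lem.taylor} at the image of $(x,m)$ by $\id+\psi$, with $T=\id+\rho\circ(\id+\psi)^{-1}$ and the field $\rho/\ell$. Using $\|\psi\|_\infty\leq Ct^{1/4}$ and the H\"older continuity of $Z$, we get
$$
\bU(\psi+\rho)=\bU(\psi)+\langle Z(x,m),\rho\rangle+O\big(\ell\,t^{1/4}+\ell^{1+\gamma}+\ell\,t^\gamma\big).
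$$
For small $\ep$ the error is a power of $t$ larger than $1$. Since $\E\rho=0$, \eqref{improved} follows.

\smallskip
\emph{Step 3: moving the player without moving the population.} Let $m$ be a smooth positive density. For $z\in\R^d$, the field $v_z=z/m$ satisfies ${\rm div}(mv_z)=0$. So its flow at time one, $\Theta_z$, preserves $m$. The solution of minimal norm in \eqref{N2} depends linearly on $\sigma$. Hence $\Theta_z=\id+\sigma^{h(z)}$, where $h$ is smooth and $h(0)=0$, and
$$
U(\Theta_z(x),m)=\bU(\sigma^{h(z)}).
$$
The map $z\mapsto\Theta_z(x)$ is a smooth chart around $x$, uniformly in $x$. By \eqref{CM}, the derivatives of order $j$ of $\phi_t$ are bounded by $C_jt^{-j/2}$ for $|h|\leq\sqrt t$. Therefore, by \eqref{improved}, if $r/\sqrt t$ is small there is a polynomial of degree less than $j$ which approximates $U(\cdot,m)$ on $B_r(x)$ within
$$
C\big(r^jt^{-j/2}+t^{1+\gamma}\big),
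$$
where $C$ depends on $j$ and $m$. Choose $\ep>0$ so that $(2-2\ep)(1+\gamma)=2+\gamma$, and then $t=r^{2-2\ep}$ and $j\geq3/\ep$. The error becomes $Cr^{2+\gamma}$.

Thus the differences of order $j$ and step $r$ of $U(\cdot,m)$ are $O(r^{2+\gamma})$. For $j\geq3$ and $\gamma\in(0,1)$, a bounded continuous function with this property belongs to $C^{2,\gamma}$ \cite[Sections 2.5.7 and 2.5.12]{Tr}. This proves (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMM} Bansil, M., M\'esz\'aros, A. R., and Mou, C. (2025). Global well-posedness of displacement monotone degenerate mean field games master equations. SIAM Journal on Control and Optimization, 63.

\bibitem{BCCD} Bayraktar, E., Cecchin, A., Cohen, A., and Delarue, F. (2021). Finite state mean field games with Wright--Fisher common noise. Journal de Math\'ematiques Pures et Appliqu\'ees, 147, 98--162.

\bibitem{Be1} Bertucci, C. (2021). Monotone solutions for mean field games master equations: finite state space and optimal stopping. Journal de l'\'Ecole polytechnique -- Math\'ematiques, 8, 1099--1132.

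\bibitem{Be2} Bertucci, C. (2021). Monotone solutions for mean field games master equations: continuous state space and common noise. arXiv:2107.09531.

\bibitem{BeMe} Bertucci, C., and Meynard, C. (2024). A study of common noise in mean field games. arXiv:2412.12741.

\bibitem{CCP} Cardaliaguet, P., Cirant, M., and Porretta, A. (2023). Splitting methods and short time existence for the master equations in mean field games. Journal of the European Mathematical Society, 25, 1823--1918.

\bibitem{CDLL} Cardaliaguet, P., Delarue, F., Lasry, J.-M., and Lions, P.-L. (2019). {\sc The Master Equation and the Convergence Problem in Mean Field Games}. Princeton University Press.

\bibitem{CSS} Cardaliaguet, P., Seeger, B., and Souganidis, P. E. (2022). Mean field games with common noise and degenerate idiosyncratic noise. arXiv:2207.10209.

\bibitem{CS} Cardaliaguet, P., and Souganidis, P. E. (2021). Weak solutions of the master equation for Mean Field Games with no idiosyncratic noise. arXiv preprint, September 2021.

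\bibitem{CS1} Cardaliaguet, P., and Souganidis, P. E. (2022). On first order mean field game systems with a common noise. Annals of Applied Probability, 32.

\bibitem{CaDe} Carmona, R., and Delarue, F. (2018). {\sc Probabilistic Theory of Mean Field Games with Applications I--II}. Springer.

\bibitem{De} Delarue, F. (2019). Restoring uniqueness to mean-field games by randomizing the equilibria. Stochastics and Partial Differential Equations: Analysis and Computations, 7, 598--678.

\bibitem{DeOu} Delarue, F., and Ouknine, Y. (2024). Intrinsic regularization by noise for 1d mean field games. arXiv preprint.

\bibitem{GaMe} Gangbo, W., and M\'esz\'aros, A. R. (2022). Global well-posedness of master equations for deterministic displacement convex potential mean field games. Communications on Pure and Applied Mathematics, 75.

\bibitem{GaSw} Gangbo, W., and \'Swi\c{e}ch, A. (2015). Existence of a solution to an equation arising from the theory of mean field games. Journal of Differential Equations, 259, 6573--6643.

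\bibitem{Gr} Gross, L. (1967). Potential theory on Hilbert space. Journal of Functional Analysis, 1, 123--181.

\bibitem{HMC} Huang, M., Malham\'e, R. P., and Caines, P. E. (2006). Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle. Communications in Information and Systems, 6, 221--252.

\bibitem{Ku} Kunita, H. (1990). {\sc Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press.

\bibitem{LL} Lasry, J.-M., and Lions, P.-L. (2007). Mean field games. Japanese Journal of Mathematics, 2, 229--260.

\bibitem{LLMW} Li, M., Liu, X., Mou, C., and Wu, Z. (2026). Master equations for mean field game of controls: a unification of weak solution notions. arXiv:2609.16524.

\bibitem{Li88} Lions, P.-L. (1988). Viscosity solutions of fully nonlinear second-order equations and optimal stochastic control in infinite dimensions. Part I: the case of bounded stochastic evolutions. Acta Mathematica, 161, 243--278.

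\bibitem{Lions} Lions, P.-L. Courses at the Coll\`ege de France.

\bibitem{Ma} Mayorga, S. (2020). Short time solution to the master equation of a first order mean field game. Journal of Differential Equations, 268, 6251--6318.

\bibitem{MoZh} Mou, C., and Zhang, J. (2019). Wellposedness of second order master equations for mean field games with nonsmooth data. arXiv:1903.09907.

\bibitem{Tr} Triebel, H. (1983). {\sc Theory of Function Spaces}. Birkh\"auser.

\end{thebibliography}

\end{document}
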